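\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\allowdisplaybreaks

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\eee}{\mathrm e}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\dd}[1]{\frac{\mathrm d}{\mathrm d#1}}

\title[Dynamics of soliton clusters]{Dynamics of soliton clusters for the nonlinear Klein--Gordon equation in dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

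\begin{document}

\begin{abstract}
We study the focusing energy-subcritical Klein--Gordon equation in dimension $d\geq2$. A soliton cluster is a solution which converges in the energy space, as $t\to\infty$, to a sum of $n$ ground states of the same sign, at rest and infinitely far apart.

We find the leading-order behaviour of every cluster, for every $n$ and without symmetry: the positions, divided by $2\log t$, converge to a packing of $n$ balls of unit diameter which is critical for the second moment. Conversely, we construct a cluster issued from arbitrary well-separated positions, and a cluster with any prescribed limit packing which is regular or locally optimal. The proofs pass through an approximate $n$-body problem whose parabolic motions follow a constrained gradient flow in the time variable $\log\log t$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Setting of the problem}
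This paper is about real-valued solutions of
\begin{equation}\label{eq:nlkg}
\partial_t^2u-\Delta u+u-f(u)=0,\qquad f(u):=|u|^{p-1}u,\qquad (t,x)\in\bR\times\bR^d .
\end{equation}
Throughout,
\[
d\geq2,\qquad 1<p<\tfrac{d+2}{d-2},\qquad\text{and }\ p\leq\tfrac d{d-2}\ \text{ if }d\geq7 .
\]
The last restriction only serves to keep the Cauchy theory elementary. We write $\bs u=(u,\partial_tu)$ and work in $\cE:=H^1(\bR^d)\times L^2(\bR^d)$. With $F(u):=|u|^{p+1}/(p+1)$, the conserved energy is
\[
E(\bs u)=\int\Big(\frac12(\partial_tu)^2+\frac12|\nabla u|^2+\frac12u^2-F(u)\Big)\ud x .
\]
The \emph{ground state} $Q$ is the positive radial $H^1$ solution of $-\Delta Q+Q=Q^p$, see \cite{BL,Kwong}. Its translates and Lorentz boosts are called \emph{solitons}.

Solutions converging to a sum of solitons with \emph{distinct} velocities were constructed by C\^ote and Mu\~noz \cite{CMu}. For the cubic equation in $\bR^3$ they were classified by Chen and Jendrej \cite{CJ}. In that regime the interactions are exponentially small in time. When the velocities coincide, the interactions govern the motion, and much less is known. Aryan \cite{Aryan} constructed a pair of solitons at distance $\sim2\log t$, for $d\leq5$ and $p>2$. To our knowledge, there is no construction with three or more solitons, and no description of all such solutions even for two.

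For kinks on the line, the corresponding questions were answered by Jendrej and Lawrie \cite{JL1,JL2}. There the kinks are ordered and only neighbours interact. In higher dimension it is not known in advance which solitons interact, the configuration may rotate or rearrange itself, and its shape is one of the unknowns.

\subsection{Main results}
Fix $n\geq2$. For $\vec a=(a_1,\ldots,a_n)\in(\bR^d)^n$ let
\[
\bs Q(\vec a):=\Big(\sum_{k=1}^nQ(\cdot-a_k),\,0\Big),\qquad \rho(\vec a):=\sum_{j<k}w(|a_j-a_k|),
\]
where
\[
w(|x|):=\frac1M\int Q(y)^pQ(y-x)\ud y,\qquad M:=\|\partial_1Q\|_{L^2}^2 .
\]
By Lemma~\ref{lem:w} below, $w(r)\sim\kappa r^{-\frac{d-1}2}\eee^{-r}$ as $r\to\infty$, for some $\kappa>0$. Thus $\rho(\vec a)$ is small exactly when the points $a_k$ are far from each other.

\begin{definition}[Soliton cluster]
A solution $\bs u\in C([T_0,\infty);\cE)$ of \eqref{eq:nlkg} is an \emph{$n$-cluster} if
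\[
\lim_{t\to\infty}\ \inf_{\vec b}\big(\|\bs u(t)-\bs Q(\vec b)\|_\cE^2+\rho(\vec b)\big)=0 .
\]
\end{definition}

For large $t$, the \emph{positions} $\vec a(t)$ of the solitons are fixed, up to relabelling, by the orthogonality conditions \eqref{eq:orth}. They are of class $C^1$. Their behaviour is described by the following finite-dimensional objects.

\begin{definition}[Balanced packing]
A \emph{packing} is a point $\vec z\in(\bR^d)^n$ with $|z_j-z_k|\geq1$ for $j\neq k$. A pair $\{j,k\}$ with $|z_j-z_k|=1$ is a \emph{contact}. The packing is \emph{balanced} if there are \emph{weights} $\mu_{jk}=\mu_{kj}\geq0$, vanishing unless $\{j,k\}$ is a contact, such that
\begin{equation}\label{eq:balanced}
z_k=\sum_{j\neq k}\mu_{jk}(z_k-z_j)\qquad\text{for all }k .
\end{equation}
\end{definition}

These are the Lagrange multiplier conditions for the \emph{second moment} $I(\vec z):=\frac12\sum_k|z_k|^2$ on the set of packings. They imply $\sum_kz_k=0$.

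\begin{mainthm}\label{thm:asym}
For every $n$-cluster $\bs u$ there is a balanced packing $\vec z^{\,\infty}$, called its \emph{limit shape}, such that as $t\to\infty$
\[
\frac{\vec a(t)}{2\log t}\to\vec z^{\,\infty},\qquad t\,\vec a\,'(t)\to2\vec z^{\,\infty},\qquad t^2\rho(\vec a(t))\to2|\vec z^{\,\infty}|^2,
\]
and $\|\bs u(t)-\bs Q(\vec a(t))\|_\cE=O(t^{-1})$. In particular,
\[
\min_{j\neq k}|a_j(t)-a_k(t)|=2\log t-\tfrac{d-1}2\log\log t+O(1).
\]
If the weights of $\vec z^{\,\infty}$ are unique, then for every pair with $\mu_{jk}>0$
\begin{equation}\label{eq:distances}
|a_j(t)-a_k(t)|=2\log t-\tfrac{d-1}2\log(2\log t)+\log\frac{\kappa}{2\mu_{jk}}+o(1).
\end{equation}
\end{mainthm}

The convergence is to a single packing, although balanced packings come in continuous families. In particular, a cluster cannot keep rotating.

The second theorem shows that clusters exist for every $n$, and that their initial positions are unconstrained.

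\begin{mainthm}\label{thm:positions}
There are $L_0,C_0>0$ with the following property. If $|a_{0,j}-a_{0,k}|\geq L_0$ for all $j\neq k$, then there is an $n$-cluster $\bs u$, defined for $t\geq0$, such that $\vec a(0)=\vec a_0$ and
\[
\|\bs u(t)-\bs Q(\vec a(t))\|_\cE^2+\rho(\vec a(t))\leq\frac{C_0}{\rho(\vec a_0)^{-1}+t^2}\qquad\text{for all }t\geq0 .
\]
\end{mainthm}

Lastly, we ask which limit shapes occur. A balanced packing is \emph{regular} if the gradients of the functions $\vec z\mapsto|z_j-z_k|$, with $\{j,k\}$ a contact, are linearly independent there, and the weights of all the contacts are positive. A packing is \emph{locally optimal} if every nearby packing which is not its image by an element of $O(d)$ has a strictly larger second moment.

\begin{mainthm}\label{thm:shapes}
\begin{enumerate}[(i)]
\item Every regular balanced packing is the limit shape of a cluster.
\item Every locally optimal packing is the limit shape of a cluster. Moreover, some cluster has a limit shape which minimises $I$ among all packings.
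\end{enumerate}
\end{mainthm}

\begin{remark}
Regular polygons and regular simplices with unit edges, centred at $0$, are regular balanced packings. So is the straight chain, for which $\mu_{k,k+1}=k(n-k)/2$. These are the numbers appearing in the asymptotics of kink clusters in \cite{JL1}. Part (ii) does not require independent contacts.
\end{remark}

\begin{remark}
For $n\leq3$ the list of limit shapes is complete. If $n=2$, the only one is the unit segment, with $\mu_{12}=\frac12$. Hence every $2$-cluster separates like the pair of \cite{Aryan}. If $n=3$, the limit shapes are exactly the equilateral triangle and the straight chain. Indeed, three positive weights give the triangle, and two force collinearity by \eqref{eq:balanced}. A single one would put the third point at the midpoint of the other two.
\end{remark}

\begin{remark}
We do not treat solitons of different signs, whose interaction is repulsive. We do not claim that every degenerate balanced packing is a limit shape, nor that the cluster in Theorem~\ref{thm:positions} is unique.
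\end{remark}

\subsection{Structure of the paper and main ideas}
Section~\ref{sec:static} computes the force between solitons and establishes the geometric properties of $\rho$. Section~\ref{sec:cauchy} recalls what we need about the Cauchy problem.

Section~\ref{sec:mod} transfers to \eqref{eq:nlkg} the key idea of \cite{JL1}. Energy conservation bounds the remainder only by $\sqrt\rho$, so quadratic error terms are as large as the force. They are absorbed by \emph{localised momenta}, a device which goes back to \cite{Jendrej} and \cite{RS}. The outcome is Newton's law $\vec a\,''\approx\nabla\rho(\vec a)$, with a relative error of order $1/|\log\rho|$.

Section~\ref{sec:nbody} contains the proof of Theorem~\ref{thm:asym}, and is where we depart from the one-dimensional theory. The function $\ell:=-\log\rho$ is almost concave, and its gradient is bounded below. This gives a version of the ejection property of \cite{JL1} in any dimension. The defect in the same inequality shows that the velocity is, on average, parallel to the force. It follows that $\vec a/\ell$, as a function of $\log\ell\approx\log\log t$, follows the gradient flow of $I$ on the set of packings, up to integrable errors. Convergence comes from the \L ojasiewicz inequality for the Lagrange function, which is a polynomial once the weights are written as squares.

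Theorem~\ref{thm:positions} is proved in Section~\ref{sec:positions}, by solving backwards from a large time and passing to a weak limit as in \cite{Martel}. In \cite{JL1} the initial positions are reached by the Poincar\'e--Miranda theorem, applied to the gaps between neighbours. We use instead the degree of a map defined on the whole configuration space. The same map controls the exponential modes, in the spirit of \cite{CMM}. Theorem~\ref{thm:shapes} is proved in Section~\ref{sec:shapes}.

\subsection{Other related results}
For other dispersive equations, solutions with strongly interacting solitons were constructed in \cite{MR,Nguyen,LY}, among others. Jendrej \cite{Jendrej} determined the separation of all unstable two-solitons with equal speeds for the generalised KdV equation.

With damping, the positions obey a first-order system, and solitons must repel in order to separate. Two-solitons of the damped Klein--Gordon equation were classified in \cite{CMYZ}. Ishizuka \cite{Ish1,Ish2} studied certain larger sign patterns, and used the defect in a Cauchy--Schwarz inequality to obtain balance equations along subsequences.

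In celestial mechanics, parabolic motions approach the set of central configurations \cite{SH}, and they exist for any initial positions \cite{MV}. Balanced packings play here the role of central configurations. The \L ojasiewicz inequality was used to exclude infinite spin in the Newtonian problem in \cite{MM,WY}. Packings of least second moment have been studied for their own sake, see \cite{GS,SHDC}.

\subsection{Notation}
Constants may depend on $d,p,n$, and further dependence is indicated. We write $A\simeq B$ if $A\lesssim B\lesssim A$. The $L^2$ product is $\la\cdot,\cdot\ra$, and a prime on a function of $t$ is a time derivative. We set $q:=\min(p,2)$.

The letter $\sigma$ denotes a pair $\{j,k\}$, and
\[
r_\sigma(\vec a):=|a_j-a_k|,\qquad D(\vec a):=\min_\sigma r_\sigma(\vec a),\qquad\ell(\vec a):=-\log\rho(\vec a).
\]
Gradients of these functions are taken in $(\bR^d)^n$. Note that $\nabla r_\sigma$ is homogeneous of degree $0$, and that \eqref{eq:balanced} reads $\vec z=\sum_\sigma\mu_\sigma\nabla r_\sigma(\vec z)$.

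\section{Solitons and interactions between them}\label{sec:static}
\subsection{The ground state}
We use the following classical facts, see \cite{BL,Kwong,CGNT,CMu}. The function $Q$ is smooth,
\[
Q(x)\simeq(1+|x|)^{-\frac{d-1}2}\eee^{-|x|},\qquad|\nabla Q|+|\nabla^2Q|\lesssim Q .
\]
The operator $L:=-\Delta+1-f'(Q)$ has kernel $\operatorname{span}(\partial_1Q,\ldots,\partial_dQ)$ and a single negative eigenvalue $-\nu^2$. Its normalised eigenfunction $Y$ is radial, and $|Y|+|\nabla Y|\lesssim Q$. For some $c,C>0$,
\begin{equation}\label{eq:coer-one}
\la g,Lg\ra\geq c\|g\|_{H^1}^2-C\big(\la g,Y\ra^2+|\la g,\nabla Q\ra|^2\big).
\end{equation}

\begin{lemma}\label{lem:w}
There is $\kappa>0$ such that, as $r\to\infty$,
\[
w(r)=\kappa r^{-\frac{d-1}2}\eee^{-r}\big(1+O(r^{-1})\big),\qquad\frac{w'(r)}{w(r)}=-1+O(r^{-1}),\qquad\frac{w''(r)}{w(r)}=1+O(r^{-1}).
\]
\end{lemma}
\begin{proof}
The radial function $W:=Q^p*Q=Mw(|\cdot|)$ satisfies $(1-\Delta)W=Q^p*Q^p=O(\eee^{-p'|x|})$ for every $p'\in(1,p)$. Let $\mathcal G$ be the Green function of $1-\Delta$. Variation of constants in the radial equation gives $W=c\,\mathcal G+O(\eee^{-p'|x|})$ for every such $p'$, and likewise for the first derivative. We have $c>0$ because $W\gtrsim Q$. The first two claims follow from the asymptotics of Bessel functions, and the third from the equation.
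\end{proof}

Consequently, when $\rho$ is small,
\begin{equation}\label{eq:ell-D}
\ell=D+O(\log\ell),\qquad w(r_\sigma)\lesssim\rho\,\eee^{-(r_\sigma-D)} .
\end{equation}

\begin{lemma}\label{lem:geom}
There is $c_0>0$ such that, whenever $\rho(\vec a)$ is small enough,
\begin{enumerate}[(i)]
\item $c_0\leq|\nabla\ell|\lesssim1$;
\item $|\nabla^2\ell|\lesssim1$ and $\nabla^2\ell(\vec v,\vec v)\leq C|\vec v|^2/\ell$ for all $\vec v$;
\item $\vec a\cdot\nabla\ell=\ell+O(\log\ell)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\nabla\ell=\rho^{-1}\sum_\sigma|w'(r_\sigma)|\nabla r_\sigma$, which is bounded. Let $\{j,k\}$ be a closest pair and $e:=(a_j-a_k)/D$. Define $\vec e$ by $e_l:=e$ if $e\cdot a_l>e\cdot a_k$, and $e_l:=0$ otherwise. Then $\vec e\cdot\nabla r_\sigma\geq0$ for every $\sigma$, and $\vec e\cdot\nabla r_{\{j,k\}}=1$. Hence $\vec e\cdot\nabla\ell\geq|w'(D)|/\rho\gtrsim1$, which proves (i).

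Put $\pi_\sigma:=w(r_\sigma)/\rho$, so that $\sum\pi_\sigma=1$. Since $|\nabla^2r_\sigma|\lesssim1/r_\sigma$, Lemma~\ref{lem:w} gives
\[
\nabla^2\ell(\vec v,\vec v)=\Big(\sum_\sigma\pi_\sigma\,\vec v\cdot\nabla r_\sigma\Big)^2-\sum_\sigma\pi_\sigma(\vec v\cdot\nabla r_\sigma)^2+O(|\vec v|^2/\ell),
\]
and (ii) follows by Cauchy--Schwarz. Finally, $\vec a\cdot\nabla r_\sigma=r_\sigma$, so $\vec a\cdot\nabla\ell=\sum\pi_\sigma r_\sigma+O(1)$. By \eqref{eq:ell-D} this equals $D+O(1)=\ell+O(\log\ell)$.
\end{proof}

\subsection{Interaction of the solitons}
Given $\vec a$, we write $Q_k:=Q(\cdot-a_k)$, $Y_k:=Y(\cdot-a_k)$ and
\[
S:=\sum_kQ_k,\qquad R_k:=S-Q_k,\qquad G:=f(S)-\sum_kf(Q_k).
\]
Let $E_0:=E(Q,0)$ and $\gamma:=(q-1)/4$.

\begin{lemma}\label{lem:inter}
If $\rho=\rho(\vec a)$ is small enough, then for all $k$
\begin{align}
\|G\|_{L^2}+\|(f'(S)-f'(Q_k))Q_k\|_{L^2}+\la Q_k,R_k\ra&\lesssim\rho^{\frac12+\gamma},\label{eq:G-size}\\
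|\la G,\nabla Q_k\ra+M\nabla_{a_k}\rho|&\lesssim\rho^{1+\gamma},\label{eq:force}\\
|E(\bs Q(\vec a))-nE_0|&\lesssim\rho .\label{eq:E-Q}
\end{align}
\end{lemma}
\begin{proof}
Since $Q\lesssim\eee^{-|x|}$, we have $\int(Q_jR_j)^\beta\lesssim\rho^{\beta'}$ for $0<\beta'<\beta$. This bounds $\la Q_k,R_k\ra$. Let $\Omega_j$ be the set where $Q_j=\max_lQ_l$. There $R_j\lesssim Q_j$, so for $\beta_1,\beta_2>0$
\begin{equation}\label{eq:cell}
\int_{\Omega_j}Q_j^{\beta_1}R_j^{\beta_2}\lesssim\rho^{\beta'}\qquad\text{if }\beta'<\min\big(\beta_2,\tfrac{\beta_1+\beta_2}2\big).
\end{equation}
On $\Omega_j$, Taylor's formula gives
\[
|G-pQ_j^{p-1}R_j|\lesssim Q_j^{p-2}R_j^2+R_j^p\lesssim Q_j^{p-q}R_j^q .
\]
Still on $\Omega_j$, both $|G|$ and $|f'(S)-f'(Q_k)|Q_k$ are $\lesssim Q_j^{p-1}R_j$; if $k\neq j$ we use $Q_k\leq R_j$. Now \eqref{eq:G-size} follows from \eqref{eq:cell}, because $1+2\gamma<q$.

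Next, on $\Omega_j$ and for every $k$,
\[
|G-pQ_k^{p-1}R_k|\,|\nabla Q_k|\lesssim Q_j^{p-1}R_j^2+Q_jR_j^p\lesssim Q_j^{p+1-q}R_j^q .
\]
The integral of the right side is $\lesssim\rho^{1+\gamma}$. Since $\int pQ_k^{p-1}R_k\nabla Q_k=-\nabla_{a_k}\int Q_k^pR_k=-M\nabla_{a_k}\rho$, we get \eqref{eq:force}.

Finally, $E(\bs Q(\vec a))-nE_0=M\rho-\int\big(F(S)-\sum F(Q_k)\big)$. On $\Omega_j$ the integrand is $O(Q_j^pR_j)$, and $\sum_j\int Q_j^pR_j=2M\rho$.
\end{proof}

\subsection{The linearised operator}
\begin{lemma}\label{lem:coer}
There are $c,C>0$ such that, if $\rho(\vec a)$ is small enough, then for all $g\in H^1$
\[
\int\big(|\nabla g|^2+g^2-f'(S)g^2\big)\geq c\|g\|_{H^1}^2-C\sum_k\big(\la g,Y_k\ra^2+|\la g,\nabla Q_k\ra|^2\big).
\]
\end{lemma}
\begin{proof}
Take $\phi_0,\ldots,\phi_n$ with $\sum\phi_k^2=1$ and $|\nabla\phi_k|\lesssim1/D$, such that for $k\geq1$ the function $\phi_k$ equals $1$ on $B(a_k,D/4)$ and vanishes outside $B(a_k,D/3)$. As $D\to\infty$, we have $f'(S)\to0$ uniformly on the support of $\phi_0$, and $f'(S)-f'(Q_k)\to0$ uniformly on the support of $\phi_k$. Up to $o(1)\|g\|_{H^1}^2$, the left side is therefore $\|\phi_0g\|_{H^1}^2+\sum_{k\geq1}\la\phi_kg,(1-\Delta-f'(Q_k))\phi_kg\ra$. Apply \eqref{eq:coer-one} to each term of the sum. Removing $\phi_k$ from the scalar products costs another $o(1)\|g\|_{H^1}^2$.
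\end{proof}

\section{Preliminaries on the Cauchy problem}\label{sec:cauchy}
Under our assumptions on $p$, equation \eqref{eq:nlkg} is locally well posed in $\cE$, see \cite{GV1,GV2}. The time of existence is bounded below in terms of the norm of the data, the flow is continuous, and $E$ is conserved. Moreover, $u\in L^p_{\rm loc}(L^{2p})$, with a bound depending only on the length of the time interval and on $\sup_t\|\bs u(t)\|_\cE$. This follows from the Sobolev inequality if $p\leq\frac d{d-2}$, and from the Strichartz estimates otherwise. Solutions are unique in this class, and $f(u)\in L^1_{\rm loc}(L^2)$.

\begin{lemma}\label{lem:weak}
Let $\bs u_m$ be solutions on $[t_0,t_1]$, bounded in $L^\infty(\cE)$, with $\bs u_m(t_0)\rightharpoonup\bs u_0$. Then the solution $\bs u$ with $\bs u(t_0)=\bs u_0$ exists on $[t_0,t_1]$, and $\bs u_m(t)\rightharpoonup\bs u(t)$ for all $t\in[t_0,t_1]$.
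\end{lemma}
\begin{proof}
By the Arzel\`a--Ascoli and Rellich theorems, every subsequence has a subsequence which converges weakly in $\cE$ at each time, with $u_m$ converging strongly in $L^p_{\rm loc}$. The limit solves \eqref{eq:nlkg} and belongs to $L^p(L^{2p})$. By uniqueness it is $\bs u$.
\end{proof}

\section{Estimates on the modulation parameters}\label{sec:mod}
\subsection{Basic modulation}
Suppose that $\eta:=\|\bs u-\bs Q(\vec b)\|_\cE^2+\rho(\vec b)$ is small. Then there is $\vec a$, with $|\vec a-\vec b|\lesssim\sqrt\eta$, such that
\begin{equation}\label{eq:orth}
\bs u=\bs Q(\vec a)+\bs g,\qquad\bs g=(g,\dot g),\qquad\la g,\nabla Q_k\ra=0\quad\text{for all }k .
\end{equation}
This is the implicit function theorem: near $\vec b$, the Jacobian of $\vec a\mapsto(\la u-S,\nabla Q_k\ra)_k$ is close to $M\,\mathrm{Id}$. See \cite[Section 4.1]{JL1} or \cite[Section 2.2]{CMYZ} for details. Among the decompositions for which
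\[
\delta:=\big(\|\bs g\|_\cE^2+\rho(\vec a)\big)^{1/2}
\]
is small, this one is unique up to relabelling, and $\vec a$ is locally a $C^1$ function of $u\in L^2$. Along a solution, we thus obtain $\vec a\in C^1$ for as long as $\delta$ stays small. We write $\rho(t)$ and $\ell(t)$ for the values at $\vec a(t)$.

The remainder satisfies
\begin{equation}\label{eq:g}
\partial_tg=\dot g+\sum_ja_j'\cdot\nabla Q_j,\qquad\partial_t\dot g=\Delta g-g+f'(S)g+G+N,
\end{equation}
where $N:=f(S+g)-f(S)-f'(S)g$. Since $S>0$, homogeneity gives
\begin{equation}\label{eq:N}
|N|\lesssim S^{p-2}g^2+\mathbf 1_{p>2}|g|^p .
\end{equation}
The exponential modes are $\alpha_k^\pm:=\la\dot g\pm\nu g,Y_k\ra$.

\begin{lemma}\label{lem:basic}
There is $C_1>0$ such that, as long as $\delta$ is small enough,
\begin{gather}
|\vec a\,'|\lesssim\delta,\qquad|\rho'|\lesssim\rho\delta,\qquad|Ma_k'+\la\dot g,\nabla Q_k\ra|\lesssim\delta^2,\label{eq:a'}\\
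|(\vec\alpha^{\,\pm})'\mp\nu\vec\alpha^{\,\pm}|\lesssim\delta^{1+2\gamma},\label{eq:alpha'}\\
\delta^2\leq C_1\big(|E(\bs u)-nE_0|+\rho+|\vec\alpha^{\,+}|^2+|\vec\alpha^{\,-}|^2\big).\label{eq:delta}
\end{gather}
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:orth} and using \eqref{eq:G-size}, we get $Ma_k'+\la\dot g,\nabla Q_k\ra=O(\delta|\vec a\,'|)$. This gives \eqref{eq:a'}.

As $\la\nabla Q,Y\ra=0$, the equations \eqref{eq:g} give
\begin{align*}
\la g,Y_k\ra'&=\la\dot g,Y_k\ra+O(\delta^2),\\
\la\dot g,Y_k\ra'&=\nu^2\la g,Y_k\ra+\la(f'(S)-f'(Q_k))g+G+N,Y_k\ra+O(\delta^2).
\end{align*}
We obtain \eqref{eq:alpha'} from \eqref{eq:G-size}, \eqref{eq:N} and $|Y_k|\lesssim Q_k\leq S$.

Finally,
\[
E(\bs u)=E(\bs Q(\vec a))-\la G,g\ra+\frac12\int\big(\dot g^2+|\nabla g|^2+g^2-f'(S)g^2\big)+O(\|g\|_{H^1}^{q+1}).
\]
Since $2\nu\la g,Y_k\ra=\alpha_k^+-\alpha_k^-$, Lemmas~\ref{lem:inter} and \ref{lem:coer} yield \eqref{eq:delta}.
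\end{proof}

For a cluster the exponential modes play no role.

\begin{lemma}\label{lem:cluster}
There is $K>0$ such that every $n$-cluster satisfies $\delta^2\leq K\rho$ for all large $t$.
\end{lemma}
\begin{proof}
Since $\delta\to0$, we have $E(\bs u)=nE_0$. Let $b_\pm:=|\vec\alpha^{\,\pm}|^2$. By Lemma~\ref{lem:basic},
\[
|b_\pm'\mp2\nu b_\pm|\leq o(1)(\rho+b_++b_-),\qquad|\rho'|\leq o(1)\rho .
\]
For large $t$, the function $b_+-b_--\rho$ therefore has positive derivative whenever it is nonnegative. It tends to $0$, so it is negative for large $t$. Hence $(b_-/\rho)'\leq-\nu b_-/\rho+o(1)$, which implies $b_-/\rho\to0$. We conclude by \eqref{eq:delta}.
\end{proof}

\subsection{Refined modulation}
Let $\chi$ be smooth, with $0\leq\chi\leq1$, equal to $1$ for $|x|\leq\frac14$ and to $0$ for $|x|\geq\frac13$. Following \cite{JL1}, we define the \emph{localised momenta} $Mv_k$ by
\begin{equation}\label{eq:v-def}
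Mv_k:=-\la\dot g,\nabla Q_k+\chi_k\nabla g\ra,\qquad\chi_k:=\chi\Big(\frac{\cdot-a_k}\ell\Big).
\end{equation}

\begin{lemma}\label{lem:newton}
Let $K\geq1$. On any time interval where $\delta^2\leq K\rho$ and $\rho$ is small enough depending on $K$, the function $\vec v$ is $C^1$ and
\begin{equation}\label{eq:newton}
|\vec v|^2\lesssim\rho,\qquad|\vec a\,'-\vec v|\lesssim\rho,\qquad|\vec v\,'-\nabla\rho(\vec a)|\lesssim\rho/\ell,
\end{equation}
with constants depending on $K$.
\end{lemma}
\begin{proof}
The first two bounds follow from \eqref{eq:a'}. Fix $k$ and a coordinate $i$. Since $L\partial_iQ=0$, \eqref{eq:g} gives
\[
\la\dot g,\partial_iQ_k\ra'=\la G+(f'(S)-f'(Q_k))g+N,\partial_iQ_k\ra-\la\dot g,a_k'\cdot\nabla\partial_iQ_k\ra .
\]
Let $\Phi:=F(S+g)-F(S)-f(S)g$. Then $\partial_i\Phi=(f(S+g)-f(S))\partial_ig+N\partial_iS$ and $\|\Phi\|_{L^1}\lesssim\|g\|_{H^1}^2$. Using \eqref{eq:g} and integrating by parts, we find
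\begin{align*}
\la\dot g,\chi_k\partial_ig\ra'={}&\int\partial_t\chi_k\,\dot g\,\partial_ig-\int\partial_ig\,\nabla\chi_k\cdot\nabla g+\int\partial_i\chi_k\Big(\frac{|\nabla g|^2+g^2-\dot g^2}2-\Phi\Big)\\
&+\la G,\chi_k\partial_ig\ra-\la N,\chi_k\partial_iS\ra+\sum_j\la\dot g,\chi_k\,a_j'\cdot\nabla\partial_iQ_j\ra .
\end{align*}
The computation is justified by mollifying in $x$, since $f(u)\in L^1_{\rm loc}(L^2)$. The right sides are continuous in $t$.

We have $|\nabla\chi_k|+|\partial_t\chi_k|\lesssim1/\ell$, so the first line is $O(\rho/\ell)$. By \eqref{eq:G-size}, the terms $\la G,\chi_k\partial_ig\ra$ and $\la(f'(S)-f'(Q_k))g,\partial_iQ_k\ra$ are $O(\rho^{1+\gamma})$. Put $\psi:=(1-\chi_k)Q_k+\chi_kR_k$. In the sum of the two identities, the terms containing $N$ or $a_j'$ cancel near $a_k$, and we are left with
\[
\big|(Mv_{k,i})'+\la G,\partial_iQ_k\ra\big|\lesssim\frac\rho\ell+\int\psi\big(|N|+|\vec a\,'||\dot g|\big).
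\]
Now $\psi\leq S$ and $\|\psi\|_{L^2}+\|\psi\|_{L^\infty}\lesssim\eee^{-\ell/5}=\rho^{1/5}$. Also $\psi S^{p-2}\lesssim\psi^{q-1}$. By \eqref{eq:N}, the last integral is $O(\rho^{1+(q-1)/5})$. It remains to apply \eqref{eq:force}.
\end{proof}

\section{Main order asymptotic behaviour of soliton clusters}\label{sec:nbody}
In this section $(\vec a,\vec v)$ is a $C^1$ curve satisfying \eqref{eq:newton} on a time interval. Constants may depend on those in \eqref{eq:newton}, and $\rho$ is assumed small in terms of them. The constant $c_0$ is always that of Lemma~\ref{lem:geom}.

\subsection{The ejection property}
Consider the bounded function
\[
\lambda:=\rho^{-1/2}\,\vec v\cdot\nabla\ell(\vec a).
\]
By \eqref{eq:newton},
\begin{equation}\label{eq:ell'}
\ell'=\lambda\sqrt\rho+O(\rho),\qquad(\rho^{-1/2})'=\tfrac12\lambda+O(\sqrt\rho).
\end{equation}

\begin{lemma}\label{lem:eject}
We have
\begin{equation}\label{eq:lambda'}
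\lambda'\leq\sqrt\rho\,\big(\tfrac12\lambda^2-|\nabla\ell|^2+C/\ell\big).
\end{equation}
If $\lambda\geq c_0$ at some time, then $\lambda\geq c_0$ at all earlier times. If the interval is $[t_0,\infty)$ and $\rho\to0$, then $\lambda\geq c_0$ on all of it.
\end{lemma}
\begin{proof}
We compute
\[
\lambda'=\tfrac12\lambda\ell'+\rho^{-1/2}\big(\vec v\,'\cdot\nabla\ell+\nabla^2\ell(\vec v,\vec a\,')\big).
\]
Since $\nabla\rho=-\rho\nabla\ell$, inequality \eqref{eq:lambda'} follows from \eqref{eq:newton}, \eqref{eq:ell'} and Lemma~\ref{lem:geom}(ii). By Lemma~\ref{lem:geom}(i),
\[
|\lambda|\leq c_0\quad\Longrightarrow\quad\lambda'\leq-\tfrac14c_0^2\sqrt\rho,
\]
which proves the second claim. On $[t_0,\infty)$, the function $\rho^{-1/2}$ is Lipschitz, so $\int^\infty\sqrt\rho\ud t=\infty$. If $\lambda<c_0$ at some time, then $\lambda\leq-c_0$ for all large $t$. By \eqref{eq:ell'}, $\rho$ is then eventually increasing and cannot tend to $0$.
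\end{proof}

\subsection{Convergence of the shape}
We will use the polynomial
\[
\cL(\vec z,\vec\beta):=\frac12|\vec z|^2-\frac12\sum_\sigma\beta_\sigma^2\big(r_\sigma(\vec z)^2-1\big).
\]
A packing $\vec z$ is balanced if and only if $(\vec z,\vec\beta)$ is a critical point of $\cL$ for some $\vec\beta$. The weights are then $\beta_\sigma^2$, and $\cL=I(\vec z)$. A polynomial has finitely many critical values \cite{BCR}, so
\begin{equation}\label{eq:finite}
I\text{ takes finitely many values on the set of balanced packings.}
\end{equation}
We also need the \L ojasiewicz inequality \cite{Loj} in the following form, obtained from the local one by a finite covering. For every compact set $\mathcal K$ and every $c\in\bR$, there are $\theta\in[\frac12,1)$ and $C,\epsilon>0$ such that
\begin{equation}\label{eq:loj}
|\cL-c|^\theta\leq C|\nabla\cL|\qquad\text{on }\mathcal K\cap\{|\cL-c|\leq\epsilon\}.
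\end{equation}

\begin{proposition}\label{prop:shape}
Assume that \eqref{eq:newton} holds on $[t_0,\infty)$ and that $\rho\to0$. Then $\vec z:=\vec a/\ell$ converges to a balanced packing $\vec z^{\,\infty}$, and $\lambda\to\sqrt2/|\vec z^{\,\infty}|$. Moreover,
\begin{equation}\label{eq:monotone}
I(\vec z(t))\leq I(\vec z(t_0))+C\ell(t_0)^{-1/2}\qquad\text{for all }t\geq t_0,
\end{equation}
where $C$ depends only on the constants in \eqref{eq:newton} and on an upper bound for $|\vec z(t_0)|$.
\end{proposition}
\begin{proof}
\textbf{Step 1.} (Energy and change of time.)
By Lemma~\ref{lem:eject}, $\lambda\simeq1$ and $\ell'\simeq\sqrt\rho$. The function $H:=\frac12|\vec v|^2-\rho$ tends to $0$, and $|H'|\lesssim\rho^{3/2}/\ell$ by \eqref{eq:newton}. Thus $|\mathrm dH/\mathrm d\ell|\lesssim\eee^{-\ell}/\ell$, and integrating from infinity gives
\begin{equation}\label{eq:H}
|\vec v|^2=2\rho\big(1+O(1/\ell)\big).
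\end{equation}
Set $\vec\xi:=\vec v/(\lambda\sqrt\rho)$. Then
\begin{equation}\label{eq:xi}
\vec\xi\cdot\nabla\ell=1,\qquad|\vec\xi|^2=\frac{2+O(1/\ell)}{\lambda^2}\simeq1,\qquad\frac{\mathrm d\vec a}{\mathrm d\ell}=\vec\xi+O(\sqrt\rho).
\end{equation}
In particular, $|\vec z|\leq|\vec z(t_0)|+C$. From now on we use the variable $\tau:=\log\ell$, in which
\begin{equation}\label{eq:z'}
\frac{\mathrm d\vec z}{\mathrm d\tau}=\vec\xi-\vec z+O(\eee^{-\tau}).
\end{equation}

\textbf{Step 2.} (The velocity aligns with the force.)
Let $\vec\varepsilon:=|\vec\xi|^2\nabla\ell-\vec\xi$. By \eqref{eq:xi},
\[
|\vec\varepsilon|^2=|\vec\xi|^4|\nabla\ell|^2-|\vec\xi|^2=|\vec\xi|^4\big(|\nabla\ell|^2-\tfrac12\lambda^2+O(1/\ell)\big).
\]
So \eqref{eq:lambda'} becomes
\begin{equation}\label{eq:lambda-tau}
\frac{\mathrm d\lambda}{\mathrm d\tau}\leq-c\,\eee^\tau|\vec\varepsilon|^2+C .
\end{equation}
Since $\lambda$ is bounded, $\int_\tau^{\tau+1}|\vec\varepsilon|^2\lesssim\eee^{-\tau}$. Summing over unit intervals, we get
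\begin{equation}\label{eq:eps}
\int_\tau^\infty|\vec\varepsilon|^2\lesssim\eee^{-\tau},\qquad\int_\tau^\infty|\vec\varepsilon|\lesssim\eee^{-\tau/2}.
\end{equation}

\textbf{Step 3.} (The second moment almost decreases.)
Lemma~\ref{lem:geom}(iii) says that $\vec z\cdot\nabla\ell=1+O(\tau\eee^{-\tau})$. Hence
\[
\vec\xi\cdot(\vec\xi-\vec z)=|\vec\xi|^2(1-\vec z\cdot\nabla\ell)+\vec z\cdot\vec\varepsilon=O(|\vec\varepsilon|+\eee^{-\tau/2}),
\]
and \eqref{eq:z'} gives
\[
\dd\tau I(\vec z)=-|\vec\xi-\vec z|^2+O(|\vec\varepsilon|+\eee^{-\tau/2}).
\]
Together with \eqref{eq:eps}, this proves \eqref{eq:monotone}. It also shows that $I(\vec z)$ has a limit $I_\infty$, and that
\begin{equation}\label{eq:tail}
\int_\tau^\infty|\vec\xi-\vec z|^2=I(\vec z(\tau))-I_\infty+O(\eee^{-\tau/2}).
\end{equation}

\textbf{Step 4.} (Finite length.)
Define $\beta_\sigma\geq0$ by
\[
\beta_\sigma^2:=\frac{|\vec\xi|^2\,|w'(r_\sigma(\vec a))|}{\rho\,r_\sigma(\vec z)} .
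\]
At the point $(\vec z,\vec\beta)$ we then have
\[
\nabla_{\vec z}\cL=\vec z-|\vec\xi|^2\nabla\ell=\vec z-\vec\xi-\vec\varepsilon .
\]
By \eqref{eq:ell-D}, $\beta_\sigma\lesssim\eee^{-(r_\sigma(\vec a)-D)/2}$ and $|r_\sigma(\vec z)^2-1|\lesssim(r_\sigma(\vec a)-D+\log\ell)/\ell$, where $D=D(\vec a)$. So $(\vec z,\vec\beta)$ is bounded and
\[
|\nabla_{\vec\beta}\cL|+|\cL-I(\vec z)|\lesssim\tau\eee^{-\tau}.
\]
In particular $\cL\to I_\infty$. Let
\[
\Theta(\tau):=\int_\tau^\infty h^2,\qquad h(\tau):=\big(|\vec\xi-\vec z|^2+|\vec\varepsilon|^2+\eee^{-\tau/2}\big)^{1/2}.
\]
We have $|\nabla\cL|+|\mathrm d\vec z/\mathrm d\tau|\lesssim h$. By \eqref{eq:eps} and \eqref{eq:tail}, $\Theta\lesssim|\cL-I_\infty|+\eee^{-\tau/2}$. Apply \eqref{eq:loj} with $c=I_\infty$; from here on the constants depend on the curve. For large $\tau$ we obtain $\Theta^\theta\lesssim|\nabla\cL|+\eee^{-\tau/4}\lesssim h$. Therefore
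\[
\Big|\frac{\mathrm d\vec z}{\mathrm d\tau}\Big|\lesssim h\lesssim\frac{h^2}{\Theta^\theta}=-\frac1{1-\theta}\,\dd\tau\Theta^{1-\theta},
\]
which is integrable. Thus $\vec z$ has a limit $\vec z^{\,\infty}$, and it is a packing because $D(\vec z)\to1$. Along a sequence of times, $h\to0$ and $\vec\beta$ converges. The limit is a critical point of $\cL$, so $\vec z^{\,\infty}$ is balanced.

\textbf{Step 5.} (The limit of $\lambda$.)
Let $\lambda_\infty:=\sqrt2/|\vec z^{\,\infty}|$. By \eqref{eq:xi} and \eqref{eq:tail}, $\int_\tau^{\tau+1}|\lambda-\lambda_\infty|\to0$. By \eqref{eq:lambda-tau}, $\mathrm d\lambda/\mathrm d\tau\leq C$. If $\lambda(\tau)\geq\lambda_\infty+2\epsilon$, then $\lambda\geq\lambda_\infty+\epsilon$ on $[\tau-\epsilon/C,\tau]$. If $\lambda(\tau)\leq\lambda_\infty-2\epsilon$, then $\lambda\leq\lambda_\infty-\epsilon$ on $[\tau,\tau+\epsilon/C]$. Both are impossible for large $\tau$.
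\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
By Lemmas~\ref{lem:cluster} and \ref{lem:newton}, Proposition~\ref{prop:shape} applies for $t_0$ large. From \eqref{eq:ell'} we get $t^2\rho\to4/\lambda_\infty^2=2|\vec z^{\,\infty}|^2$. Hence $\ell\sim2\log t$ and $\vec a/(2\log t)\to\vec z^{\,\infty}$. The bound on the remainder and the formula for the least distance follow from Lemmas~\ref{lem:cluster} and \ref{lem:w}.

By \eqref{eq:H}, $|t\vec v|\to2|\vec z^{\,\infty}|$. By \eqref{eq:newton} and Lemma~\ref{lem:geom}(iii),
\[
(\vec a\cdot\vec v)'=-\rho\ell+O(\rho\log\ell)=-\big(4|\vec z^{\,\infty}|^2+o(1)\big)\frac{\log t}{t^2}.
\]
Since $\vec a\cdot\vec v\to0$, integration from infinity gives $\vec z^{\,\infty}\cdot t\vec v\to2|\vec z^{\,\infty}|^2$. Hence $|t\vec v-2\vec z^{\,\infty}|^2\to0$, and so $t\vec a\,'\to2\vec z^{\,\infty}$.

Finally, $|(\nabla\rho(\vec a))'|\lesssim t^{-3}$. For fixed small $\epsilon>0$, \eqref{eq:newton} therefore gives
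\[
t\big(\vec v((1+\epsilon)t)-\vec v(t)\big)=\epsilon t^2\nabla\rho(\vec a(t))+O(\epsilon^2)+o(1).
\]
The left side tends to $-2\epsilon\vec z^{\,\infty}/(1+\epsilon)$. Letting $\epsilon\to0$, we find $t^2\nabla\rho\to-2\vec z^{\,\infty}$, that is,
\[
\sum_\sigma\tfrac12t^2w(r_\sigma(\vec a))\,\nabla r_\sigma(\vec z^{\,\infty})\to\vec z^{\,\infty}.
\]
The coefficients are bounded and positive, and they tend to $0$ if $\sigma$ is not a contact. So each of their limit points is a system of weights. If the weights are unique, then $t^2w(r_\sigma(\vec a))\to2\mu_\sigma$, and Lemma~\ref{lem:w} gives \eqref{eq:distances}.
\end{proof}

\section{Existence of a cluster for prescribed initial positions}\label{sec:positions}
\subsection{Solving backwards in time}
Let $\rho(\vec b)$ be small, and let $\vec v_T\in(\bR^d)^n$ and $\vec\zeta\in\bR^n$ satisfy
\begin{equation}\label{eq:admissible}
|\vec v_T|\leq2\sqrt{\rho(\vec b)},\qquad|\vec\zeta|\leq\sqrt{\rho(\vec b)} .
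\end{equation}
We define a state $\bs Q(\vec b)+\bs g$ with $g$ and $\dot g$ in the span of the functions $Y_k$ and $\partial_iQ_k$ centred at $\vec b$. First $g$, and then $\dot g$, is determined by
\begin{gather*}
\la g,\nabla Q_k\ra=0,\qquad\la g,Y_k\ra=-\frac{\zeta_k}{2\nu},\\
\la\dot g,\nabla Q_k+\chi_k\nabla g\ra=-Mv_{T,k},\qquad\la\dot g,Y_k\ra=\frac{\zeta_k}2 .
\end{gather*}
Both linear systems are close to a fixed invertible diagonal system. The state therefore depends continuously on $(\vec b,\vec v_T,\vec\zeta)$. Its parameters are
\[
\vec a=\vec b,\qquad\vec v=\vec v_T,\qquad\vec\alpha^{\,+}=0,\qquad\vec\alpha^{\,-}=\vec\zeta,
\]
and $\delta^2+|E-nE_0|\leq C_2\rho(\vec b)$ for some constant $C_2$. We call it the \emph{final state} with data $(\vec b,\vec v_T,\vec\zeta)$.

\begin{lemma}\label{lem:backward}
There are $K,\rho_1>0$ with the following property. Let $\bs u(T)$ be a final state with $\rho(T)\leq\rho_1$ and $\lambda(T)\geq c_0$. Backwards from $T$, and for as long as $\rho\leq2\rho_1$ and $|\vec\alpha^{\,-}|^2\leq2\rho$, the solution exists and satisfies
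\[
\delta^2\leq K\rho,\qquad(\rho^{-1/2})'\simeq1 .
\]
Moreover, $(|\vec\alpha^{\,-}|^2/\rho)'<0$ whenever $|\vec\alpha^{\,-}|^2\geq\rho/2$.
\end{lemma}
\begin{proof}
Let $K:=C_2+C_1(C_2+4)$, and consider an interval ending at $T$ on which, in addition, $\delta^2\leq2K\rho$. If $\rho_1$ is small, Lemmas~\ref{lem:newton} and \ref{lem:eject} give $\lambda\geq c_0$ there. So $(\rho^{-1/2})'\simeq1$, and in particular $\rho(T)\leq\rho(t)$. By \eqref{eq:a'} and \eqref{eq:alpha'},
\[
\Big(\frac{|\vec\alpha^{\,\pm}|^2}\rho\Big)'=\pm2\nu\frac{|\vec\alpha^{\,\pm}|^2}\rho+O(\rho^\gamma).
\]
This proves the last claim. Since $\vec\alpha^{\,+}(T)=0$, it also gives $|\vec\alpha^{\,+}|^2\leq\rho$. Then \eqref{eq:delta} yields $\delta^2\leq C_1(C_2+4)\rho\leq K\rho$, and we conclude by continuity.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $\bs u_m$ be solutions on $[T_0,T_m]$, with $T_m\to\infty$, such that $\delta_m^2\leq K\rho_m\leq K\rho_1$ and $\vec a_m(T_0)$ is bounded. Then a subsequence of $\vec a_m$ converges locally uniformly to the positions $\vec a$ of a solution on $[T_0,\infty)$ which satisfies $\delta^2\leq K\rho$.
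\end{lemma}
\begin{proof}
By \eqref{eq:a'}, the functions $\vec a_m$ are uniformly Lipschitz. Extract a subsequence so that they converge locally uniformly and $\bs u_m(T_0)$ converges weakly. By Lemma~\ref{lem:weak}, there is a solution $\bs u$ on $[T_0,\infty)$ with $\bs g_m(t)\rightharpoonup\bs u(t)-\bs Q(\vec a(t))$ for every $t$. The conditions \eqref{eq:orth} and the bound on $\delta$ pass to the weak limit.
\end{proof}

\subsection{The degree argument}
\begin{proof}[Proof of Theorem~\ref{thm:positions}]
Choose $L_0$ so large that $\rho(\vec a_0)<\rho_1$, and fix $T>0$. Let $\mathcal B$ be the closed unit ball of $\bR^n$. We define a map $\Psi$ from $(\bR^d)^n\times\mathcal B$ to itself.

If $\rho(\vec b)\geq\rho_1$, we set $\Psi(\vec b,\vec\omega):=(\vec b,\vec\omega)$. If $\rho(\vec b)\leq\rho_1$, we let $\bs u(T)$ be the final state with data
\[
\vec b,\qquad\vec v_T:=\sqrt{\rho(\vec b)}\,\frac{\nabla\ell(\vec b)}{|\nabla\ell(\vec b)|},\qquad\vec\zeta:=\sqrt{\rho(\vec b)}\,\vec\omega .
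\]
Then $\lambda(T)=|\nabla\ell(\vec b)|\geq c_0$, so Lemma~\ref{lem:backward} applies. Let $T_1$ be the largest $t\in[0,T]$ at which $t=0$, or $\rho=\rho_1$, or $|\vec\alpha^{\,-}|^2=\rho$. We set
\[
\Psi(\vec b,\vec\omega):=\Big(\vec a(T_1),\ \frac{\vec\alpha^{\,-}(T_1)}{\sqrt{\rho(T_1)}}\Big).
\]
If $\rho(\vec b)=\rho_1$ or $|\vec\omega|=1$, then $T_1=T$ and $\Psi(\vec b,\vec\omega)=(\vec b,\vec\omega)$. In particular the two definitions agree.

On $(T_1,T]$ we have $\rho<\rho_1$ and $|\vec\alpha^{\,-}|^2<\rho$. If $T_1>0$, then by Lemma~\ref{lem:backward} one of these inequalities is strictly reversed just before $T_1$. By continuity of the flow, $T_1$ is thus a continuous function of $(\vec b,\vec\omega)$, and so is $\Psi$.

By \eqref{eq:a'}, the first component of $\Psi$ differs from $\vec b$ by at most $CT$. Take $R>CT$. On the boundary of $B(\vec a_0,R)\times\mathcal B$, the linear homotopy from $\Psi$ to the identity avoids the point $(\vec a_0,0)$. Hence $\Psi$ has degree one over this point, and $\Psi(\vec b,\vec\omega)=(\vec a_0,0)$ for some $(\vec b,\vec\omega)$.

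As $\rho(\vec a_0)<\rho_1$, we must have $\rho(\vec b)<\rho_1$. At time $T_1$ we have $\rho<\rho_1$ and $\vec\alpha^{\,-}=0$, so $T_1=0$. We have found a solution on $[0,T]$ with
\[
\vec a(0)=\vec a_0,\qquad\delta^2\leq K\rho,\qquad\rho(t)^{-1/2}\geq\rho(\vec a_0)^{-1/2}+ct,
\]
where $K$ and $c>0$ are independent of $T$ and $\vec a_0$. Let $T\to\infty$ and apply Lemma~\ref{lem:limit}. The limit has the same three properties on $[0,\infty)$.
\end{proof}

\section{Existence of a cluster for a prescribed limit shape}\label{sec:shapes}
\subsection{Locally optimal packings}
\begin{proof}[Proof of Theorem~\ref{thm:shapes}(ii)]
Let $Z$ be either the $O(d)$-orbit of a locally optimal packing, or the set of all global minimisers of $I$. Then $Z$ is compact, and $I$ has a constant value $I_Z$ on it. For some $\epsilon>0$, we have $I>I_Z$ on all packings with $0<\operatorname{dist}(\cdot,Z)\leq\epsilon$. By compactness and \eqref{eq:finite}, there is $\eta>0$ such that
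\begin{itemize}
\item $I\geq I_Z+\eta$ on the packings at distance $\epsilon$ from $Z$;
\item no balanced packing has second moment in $(I_Z,I_Z+\eta)$.
\end{itemize}

Take $\vec z^{\,*}\in Z$. We have $D(\vec z^{\,*})=1$, since otherwise a contraction would decrease $I$. Let $\bs u$ be the cluster constructed in Section~\ref{sec:positions} for $\vec a_0:=L\vec z^{\,*}$, with $L$ large. It satisfies \eqref{eq:newton} on $[0,\infty)$ with constants independent of $L$. The curve $\hat z:=\vec a/D(\vec a)$ consists of packings and starts at $\vec z^{\,*}$. By \eqref{eq:ell-D} and \eqref{eq:monotone},
\[
I(\hat z(t))\leq I_Z+O(L^{-1/2})\leq I_Z+\eta/2\qquad\text{for all }t\geq0 .
\]
So $\hat z$ stays within distance $\epsilon$ of $Z$. Its limit is the limit shape of $\bs u$, hence is balanced. It must have second moment $I_Z$, so it belongs to $Z$. When $Z$ is an orbit, we obtain each of its points by applying elements of $O(d)$ to $\bs u$.
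\end{proof}

\subsection{Regular packings}
\begin{proof}[Proof of Theorem~\ref{thm:shapes}(i)]
Let $\vec z^{\,*}$ be a regular balanced packing with weights $\mu_\sigma$. In this proof, $\sigma$ runs over its contacts.

\textbf{Step 1.} (Coordinates.)
Let $\vec P(\vec z):=\sum_\sigma\mu_\sigma\nabla r_\sigma(\vec z)$. Then $\vec P(\vec z^{\,*})=\vec z^{\,*}$ and $|\vec z^{\,*}|^2=\sum_\sigma\mu_\sigma$. Let $\mathcal N$ be the injective matrix with columns $\nabla r_\sigma(\vec z^{\,*})$, and let $\Pi$ be the orthogonal projection on $\mathcal T:=\ker\mathcal N^{\rm T}$. The operator
\[
A:=\Pi\big(\mathrm{Id}-\nabla\vec P(\vec z^{\,*})\big)\big|_{\mathcal T}
\]
is symmetric. Fix $\theta\in(0,\frac12)$ which is not an eigenvalue of $A$.

We use the variable $s:=\log t$. For large $s$, define $\Lambda(s)$ by $w(\Lambda)=t^{-2}$. By Lemma~\ref{lem:w}, $\Lambda=2s+O(\log s)$ and $\mathrm d\Lambda/\mathrm ds=2+O(1/s)$. We now put $\vec z:=\vec a/\Lambda$ and
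\[
\vec h:=\Pi(\vec z-\vec z^{\,*}),\qquad y_\sigma:=r_\sigma(\vec a)-\Lambda+\log(2\mu_\sigma),\qquad\vec U:=t\vec v-2\vec P(\vec z),\qquad X:=(\vec y,\vec U).
\]
The map $\vec z\mapsto(\vec h,(r_\sigma(\vec z))_\sigma)$ is a diffeomorphism near $\vec z^{\,*}$. So, for large $s$, small values of $(\vec h,X)$ determine $(\vec a,\vec v)$ continuously, with $\vec z$ near $\vec z^{\,*}$. We work in the region
\begin{equation}\label{eq:region}
|\vec h|\lesssim s^{-\theta},\qquad|X|\lesssim s^{-3\theta/4}.
\end{equation}
There $r_\sigma(\vec z)=1+O(1/s)$, whence $\vec z-\vec z^{\,*}=\vec h+O(s^{-2\theta})$. Pairs which are not contacts contribute $O(\eee^{-cs})$ to $t^2\rho$. Lemma~\ref{lem:w} thus gives
\begin{equation}\label{eq:rho-region}
t^2\rho=2\sum_\sigma\mu_\sigma\eee^{-y_\sigma}+O(1/s),\qquad t^2\nabla\rho=-2\sum_\sigma\mu_\sigma\eee^{-y_\sigma}\nabla r_\sigma(\vec z)+O(1/s).
\end{equation}

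\textbf{Step 2.} (The equations.)
As long as \eqref{eq:newton} and \eqref{eq:region} hold,
\begin{align}
\Lambda\frac{\mathrm d\vec z}{\mathrm ds}&=\vec U+2\big(\vec P(\vec z)-\vec z\big)+O(1/s),\label{eq:z-s}\\
\frac{\mathrm d\vec U}{\mathrm ds}&=\vec U+2\sum_\sigma\mu_\sigma(1-\eee^{-y_\sigma})\nabla r_\sigma(\vec z)+O(1/s),\label{eq:U-s}\\
\frac{\mathrm dy_\sigma}{\mathrm ds}&=\nabla r_\sigma(\vec z)\cdot\big(\vec U+2\vec P(\vec z)\big)-2+O(1/s).\notag
\end{align}
In \eqref{eq:U-s} we used $\mathrm d\vec z/\mathrm ds=O(1/s)$, which follows from \eqref{eq:z-s}. Since $\nabla r_\sigma(\vec z^{\,*})\cdot\vec z^{\,*}=1$, we obtain
\begin{equation}\label{eq:X-s}
\frac{\mathrm dX}{\mathrm ds}=BX+O(s^{-\theta}),\qquad B(\vec y,\vec U):=\big(\mathcal N^{\rm T}\vec U,\ \vec U+2\mathcal N\mu\vec y\big),
\end{equation}
where $\mu:=\operatorname{diag}(\mu_\sigma)$.

Let $(\vec y,\vec U)$ be an eigenvector of $B$ with eigenvalue $\beta$. If $\vec y=0$, then $\beta=1$. Otherwise $\beta(\beta-1)$ is an eigenvalue of $2\mathcal N^{\rm T}\mathcal N\mu$, hence is positive. In both cases $\beta$ is real and nonzero. We split $X=X^++X^-$ along the unstable and stable subspaces of $B$, and give these subspaces Euclidean norms for which $\pm\la BX^\pm,X^\pm\ra\geq c|X^\pm|^2$. The flow $\eee^{sB}$ multiplies $\Pi\vec U$ by $\eee^s$, so $\Pi\vec U=0$ on the stable subspace.

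Assume that $X^+=0$ at a time $T$, and consider earlier times. As $\Pi\nabla r_\sigma(\vec z)=O(s^{-\theta})$, equation \eqref{eq:U-s} gives $\dd s\Pi\vec U=\Pi\vec U+O(s^{-7\theta/4})$. Integrating backwards from $T$, we get $|\Pi\vec U|\lesssim s^{-7\theta/4}$. The projection of \eqref{eq:z-s} then reads
\begin{equation}\label{eq:h-s}
s\frac{\mathrm d\vec h}{\mathrm ds}=-A\vec h+O(s^{-7\theta/4}).
\end{equation}
Let $\tilde X:=s^{3\theta/4}X$ and $\tilde h:=s^\theta\vec h$. By \eqref{eq:X-s} and \eqref{eq:h-s},
\begin{equation}\label{eq:rescaled}
\frac{\mathrm d\tilde X}{\mathrm ds}=B\tilde X+O(s^{-\theta/4}),\qquad s\frac{\mathrm d\tilde h}{\mathrm ds}=(\theta-A)\tilde h+O(s^{-3\theta/4}),
\end{equation}
with constants independent of $T$. We split $\tilde h=\tilde h^++\tilde h^-$ along the positive and negative spectral subspaces of $\theta-A$.

\textbf{Step 3.} (Shooting.)
Fix $T_0$ large and let $T>T_0$. Put
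\[
\omega:=\big(\tilde X^-,\ \tilde h^-,\ \vec\alpha^{\,-}/\sqrt\rho\big),
\]
and let $\mathcal B$ be the product of the three corresponding closed unit balls. For each point of $\mathcal B$, let $\bs u(T)$ be the final state for which $\omega(T)$ is that point and $\tilde X^+(T)=\tilde h^+(T)=0$. By \eqref{eq:rho-region}, at time $T$
\[
\frac{\vec v}{\sqrt\rho}=\sqrt2\,\frac{\vec z^{\,*}}{|\vec z^{\,*}|}+o(1),\qquad\nabla\ell=\frac{\vec z^{\,*}}{|\vec z^{\,*}|^2}+o(1),
\]
where $o(1)\to0$ as $T_0\to\infty$. So \eqref{eq:admissible} holds, and $\lambda(T)=\sqrt2|\nabla\ell|+o(1)\geq c_0$.

In the region \eqref{eq:region} we have $\rho\simeq t^{-2}$, so $\rho\leq\rho_1$ for $t\geq T_0/2$. Lemma~\ref{lem:backward}, and hence \eqref{eq:newton} and \eqref{eq:rescaled}, therefore apply backwards from $T$ for as long as $t\geq T_0/2$, $|\vec\alpha^{\,-}|^2\leq2\rho$, and the four norms $|\tilde X^\pm|$, $|\tilde h^\pm|$ are at most $2$.

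By \eqref{eq:rescaled}, each of $|\tilde X^+|$ and $|\tilde h^+|$ has positive derivative whenever it equals $1$. So they stay below $1$ backwards in time. By \eqref{eq:rescaled} and Lemma~\ref{lem:backward}, the norm of each component of $\omega$ has negative derivative whenever it equals $1$. So, backwards in time, $\omega$ leaves $\mathcal B$ transversally as soon as it meets $\partial\mathcal B$.

Suppose that every one of these solutions meets $\partial\mathcal B$ during $[T_0,T]$, and let $T_1$ be the largest time at which it does. By transversality, $T_1$ depends continuously on $\omega(T)$. Then $\omega(T)\mapsto\omega(T_1)$ is a retraction of $\mathcal B$ onto its boundary, contrary to Brouwer's theorem. Hence some solution satisfies \eqref{eq:region} and $\delta^2\leq K\rho$ on all of $[T_0,T]$.

We let $T\to\infty$ and apply Lemma~\ref{lem:limit}. The limit satisfies $\delta^2\lesssim t^{-2}$ and $|\vec a/\Lambda-\vec z^{\,*}|\lesssim(\log t)^{-\theta}$ for $t\geq T_0$. It is a cluster with limit shape $\vec z^{\,*}$.
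\end{proof}

\end{document}
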